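\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate]{leftmargin=1.5em}
\setlist[itemize]{leftmargin=1.5em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\begin{document}
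\title{Front formation near stable semi-geostrophic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the unforced three-dimensional semi-geostrophic equations in a horizontally periodic layer can become singular in finite time. This happens for an open set of data, which contains arbitrarily small $C^{2,\alpha}$ perturbations of a stable jet and of the state of rest. Following the approach of Choi and Jeong to Hill's vortex, we combine orbital stability with an estimate on the shift to show that a warm anomaly on the ground is drawn into a long filament. We then show that convexity of the potential limits the length of such a filament. For the two-dimensional equations in a disc, the same scheme produces a jump discontinuity from smooth data.
\end{abstract}

\section{Introduction}

\subsection{Semi-geostrophic equations and a zonal jet}

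Weather fronts are narrow zones across which wind and temperature change abruptly. They arise out of smooth large-scale flows, and the semi-geostrophic equations are the classical model for this process \cite{HB,Ho}. We study these equations in a periodic layer between two rigid lids,
\[
\Omega=\T\times(0,1),\qquad \T=(\R/L\Z)\times(\R/2\pi\Z),\qquad x=(x_h,x_3).
\]
The unknowns are the velocity $u$ and the pressure $p$, both periodic in $x_h$. With $P=\frac12|x_h|^2+p$ and $J(v_1,v_2,v_3)=(-v_2,v_1,0)$, the equations read
\begin{equation}\label{SG}
\left\{\begin{aligned}
&\rd_t\nb P+(u\cdot\nb)\nb P=J(\nb P-x),\qquad \nb\cdot u=0&&\text{in }\Omega,\\
&u_3=0&&\text{on }\rd\Omega.
\end{aligned}\right.
\end{equation}
The geostrophic wind is $J\nb p$ and the potential temperature is $\rd_3p$. Their gradients are thus measured by $D^2p$.

We call $P$ a \emph{potential} if $p$ is Lipschitz and $P$ is convex on $\R^2\times[0,1]$. Convexity is the stability principle of Cullen and Purser \cite{CP}. To a potential we associate its Legendre transform and a measure on $\T\times\R$,
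\[
P^*(y)=\max_{x\in\R^2\times[0,1]}\big(x\cdot y-P(x)\big),\qquad \rho=(\nb P)_\#(\mathbf 1_\Omega\,dx).
\]
In these \emph{dual variables}, \eqref{SG} becomes an active scalar equation:
\begin{equation}\label{dual}
\rd_t\rho+\nb\cdot(\rho U)=0,\qquad U=J(y-\nb P^*).
\end{equation}
We use three notions of solution on $[0,T]$, and ignore additive functions of time in $p$.
\begin{itemize}
\item A \emph{classical solution} solves \eqref{SG} with $\nb p\in C^1([0,T]\times\Ob)$, $u\in C([0,T];C^1(\Ob))$ and $D^2P(0)>0$ on $\Ob$.
\item A \emph{weak solution} is a family of potentials, with $p$ continuous in $(t,x)$ and uniformly Lipschitz in $x$, such that $\rho$ is a bounded function solving \eqref{dual} in the sense of distributions.
\item A \emph{regular solution} is a weak solution with $\sup_{t\le T}\nrm{D^2p(t)}_{L^\infty}<\infty$.
\end{itemize}
Classical solutions are regular, and regular solutions are unique (Proposition \ref{prop:flow}).

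For $0<\kappa<1$, let $F'$ be the inverse of $s\mapsto s+\kappa\sin s$, with $F(0)=0$. Then
\[
\bar P(x)=\tfrac12x_1^2+F(x_2)+\tfrac12x_3^2,\qquad \bar p=\bar P-\tfrac12|x_h|^2,\qquad u=(x_2-F'(x_2))e_1
\]
is a steady solution, which we call the \emph{jet}. Its translate by $\tau e_2$ is given for $y\in\Ob$ by
\begin{equation}\label{jet}
\bar P^*_\tau=\tfrac12|y|^2-\kappa\cos(y_2-\tau),\qquad \bar\rho_\tau=1+\kappa\cos(y_2-\tau),\qquad \bar U_\tau=\kappa\sin(y_2-\tau)e_1,
\end{equation}
up to a constant in $\bar P^*_\tau$. The density $\bar\rho_\tau$ vanishes outside $\Ob$, and we write $\bar\rho$ for $\tau=0$. Unless stated otherwise, we assume
\begin{equation}\label{param}
0<L<2\pi,\qquad 0<\kappa<\frac{\lambda-1}{3\lambda+1},\qquad\text{where }\lambda=\min\{4,\,4\pi^2/L^2\}.
\end{equation}
In particular $\kappa<1/4$.

\subsection{Main results}

Our main result shows that smooth solutions of \eqref{SG} need not stay smooth.

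\begin{customthm}{A}\label{thm:A}
Let $0<\alpha<1/16$ and $\delta>0$. There exist $T<\infty$ and $p_0\in C^\infty(\Ob)$ with
\[
D^2P_0>0\ \text{ on }\Ob,\qquad \nrm{p_0-\bar p}_{C^{2,\alpha}(\Ob)}<\delta,
\]
for which the following holds. A classical solution with datum $p_0$ exists for a short time, but every weak solution on $[0,T]$ with this datum satisfies
\[
\sup_{0\le t\le T}\nrm{D^2p(t)}_{L^\infty(\Omega)}=\infty .
\]
In particular, the classical solution cannot be continued to $[0,T]$. The same is true, with the same $T$, for all smooth data in a $C^2$ neighborhood of $p_0$.
\end{customthm}

The jet may be arbitrarily weak. Hence there is no global regularity even for small data.

\begin{corollary}[Blow-up near the state of rest]\label{cor:rest}
Let $L>0$ be arbitrary and $0<\alpha<1/16$. Every $C^{2,\alpha}$ neighborhood of the stratified state of rest $p=\frac12x_3^2$ contains a smooth datum whose classical solution breaks down in finite time.
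\end{corollary}

The proof of Theorem \ref{thm:A} needs control of the flow for a time which is a negative power of the size of the perturbation. This is provided by the next result, whose constants do not depend on $T$.

\begin{customthm}{B}\label{thm:B}
There are $m_0,C>0$, depending only on $L$ and $\kappa$, with the following property. Consider a regular solution on $[0,T]$ such that
\begin{equation}\label{hyp}
\rho_0\le2,\qquad \supp\rho_0\subset\T\times[-1,2],\qquad \nrm{\rho_0-\bar\rho}_{L^1}\le m
\end{equation}
for some $m\le m_0$. Then there is a shift $\tau\in C^1([0,T])$ with $\tau(0)=0$ such that, for all $t\in[0,T]$,
\begin{enumerate}[label=(\Roman*),leftmargin=3em]
\item $\displaystyle\nrm{\rho(t)-\bar\rho_{\tau(t)}}_{L^2(\Omega)}^2+\int_{(\T\times\R)\setminus\Omega}\rho(t)\,dy\le Cm$;
\item $\nrm{U(t)-\bar U_{\tau(t)}}_{L^\infty(\Omega)}+|\tau'(t)|\le Cm^{1/16}$.
\end{enumerate}
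\end{customthm}

Lastly, we consider the two-dimensional equations in the unit disc $B$. These are \eqref{SG} and \eqref{dual} with the third component removed and $u$ tangent to $\rd B$. The maximum defining $P^*$ is taken over $\overline B$, and weak solutions are defined as above. Here we obtain a front in the strict sense.

\begin{customthm}{C}\label{thm:C}
For every $\delta>0$ there are $T<\infty$ and $P_0\in C^\infty(\overline B)$, with $D^2P_0>0$ and $\nrm{\nb P_0-x}_{L^\infty}<\delta$, such that for every weak solution on $[0,T]$ with this datum, $P(T)$ is not differentiable at some point of $B$.
\end{customthm}

To our knowledge, these are the first proofs of singularity formation from smooth data for the unforced semi-geostrophic equations in a bounded or periodic domain. Let us say what they leave open. Theorem \ref{thm:A} gives unbounded gradients but does not assert that a jump appears, and its data are small only in $C^{2,\alpha}$ with $\alpha<1/16$. Both mechanisms use the boundary, so they do not decide global regularity on the two-dimensional torus.

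\subsection{Related works}

\noindent\textbf{Frontogenesis}. Hoskins and Bretherton \cite{HB} found solutions whose temperature gradient becomes infinite on a lid in finite time. These solutions depend on a single horizontal variable, apart from a prescribed background which is unbounded in space: a linear strain, or a uniform temperature gradient. The reduction makes the equations explicitly solvable. This is the closest earlier result, and the physical mechanism behind Theorem \ref{thm:A} is theirs. No such reduction is available for \eqref{SG} in $\Omega$, where a flow depending on one horizontal variable is steady. Cullen and Purser \cite{CP} proposed a continuation past the singular time, in which fronts are discontinuities of $\nb P$.

\medskip
\noindent\textbf{Existence theory}. Global weak solutions in dual variables go back to Benamou and Brenier \cite{BB98}. Lagrangian and Eulerian weak solutions were obtained in \cite{CF} and \cite{ACDF2,ACDF3}. Smooth solutions are known for short times in periodic settings \cite{Lo,CCF}. Feldman and Tudorascu \cite{FT} proved weak--strong uniqueness under uniform convexity.

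\medskip
\noindent\textbf{Stability and filamentation}. Choi and Jeong \cite{CJ} proved that perturbations of Hill's vortex develop long tails. They turn orbital stability in integral norms into uniform control of the velocity, estimate the unknown shift, and then follow particles along the explicit reference flow. We take this strategy from them. Defining the shift by a Fourier phase is an idea of Jeong, Yao and Zhou \cite{JYZ}. Our stability proof adapts the energy--enstrophy argument for sinusoidal Euler flows, for which see \cite{WZ}. Stability by rearrangements was studied for semi-geostrophic flows in \cite{CD}.

\medskip
\noindent\textbf{Convexity and optimal transport}. A planar convex function with Hessian determinant bounded below cannot be affine on a segment, by a theorem of Alexandrov. This fails in three dimensions, but Mooney \cite{Mo} showed that such segments cannot fill a surface. Lemma \ref{lem:short} is a quantitative statement in this spirit. Theorem \ref{thm:C} is a dynamical version of Caffarelli's observation \cite{Ca} that optimal maps onto non-convex sets may be discontinuous. The proofs below do not rely on these results.

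\subsection{Ideas of the proof}

\begin{itemize}
\item \textbf{Stability and the shift (Theorem \ref{thm:B}).} The energy is a squared Wasserstein distance, and the jet maximizes it among its rearrangements. This gives (I). The arithmetic--geometric mean inequality makes $P^*-\bar P^*_\tau$ a subsolution of a linear elliptic problem. Together with convexity, this yields (II).

\item \textbf{Filamentation.} We warm the ground by an amount $a$ along a thin stripe across the jet. In dual variables this cuts a groove of depth $a$ into the support of $\rho$. By (II), the groove is stretched to length comparable to $t$. This does not require any bound on $\nb U$ uniform in the perturbation.

\item \textbf{A warm filament cannot be long.} Along the groove, $P^*$ is constant on vertical segments of length $a$. So $\rd_{33}P^*$ is small in a tube around the groove. Since $\det D^2P^*=\rho$, either $\rho$ is small there or the horizontal second derivatives are large. By (I), both can happen only on a volume $O(m)$. The length of the groove is therefore $O(m/a^2)$, which bounds the lifespan.
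\end{itemize}

\subsection{Organization of the paper}

Section 2 collects facts on dual variables and proves local existence. Theorem \ref{thm:B} is proved in Section 3. Theorems \ref{thm:A} and \ref{thm:C} and Corollary \ref{cor:rest} are proved in Section 4. Constants $c,C>0$ depend only on $L$ and $\kappa$ unless stated otherwise.

\section{Preliminaries}

\subsection{Dual variables}

Let $W$ be the quadratic Wasserstein distance on $\T\times\R$. For a compactly supported density $\rho$ of mass $|\Omega|$, define the energy
\[
E[\rho]=\tfrac12W^2(\rho,\mathbf 1_\Omega).
\]
A potential is \emph{regular} if $\nu I\le D^2P\le\nu^{-1}I$ almost everywhere for some $\nu>0$.

\begin{lemma}\label{lem:dual}
Let $P$ be a regular potential and $S=\nb P(\Ob)\subset\T\times\R$.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item $P^*$ is convex with Lipschitz gradient, $P^*-\frac12|y_h|^2$ is periodic in $y_h$, and $0\le\rd_3P^*\le1$.
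\item $S=\supp\rho$. Outside $S$ we have $\rd_3P^*\in\{0,1\}$. Moreover $\rho=\det D^2P^*$ almost everywhere.
\item If $x_3=0$ and $a<\rd_3P(x)$, then $y=(\nb_hP(x),a)$ satisfies $y\notin S$ and $\rd_3P^*(y)=0$.
\item $E[\rho]=\frac12\int|y-\nb P^*(y)|^2\rho\,dy$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniform convexity, the maximum defining $P^*(y)$ is attained at a single point $x=\nb P^*(y)$, which is a Lipschitz function of $y$. Periodicity follows from that of $p$. This gives (a).

On $S$, the map $\nb P^*$ is the inverse of the bi-Lipschitz map $\nb P$, so $\rho=\det D^2P^*$ there, and $\rho$ is bounded below on $S$. If the maximum point has $0<x_3<1$, then $y=\nb P(x)\in S$. Hence $\rd_3P^*$ is locally constant outside $S$, and $\det D^2P^*=0$ there. This gives (b).

In (c), the concave function $x'\mapsto x'\cdot y-P(x')$ has gradient $(0,0,a-\rd_3P(x))$ at $x$. This vector points out of the layer, so $x=\nb P^*(y)$. Since $y\neq\nb P(x)$, we have $y\notin S$.

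For (d), note that
\[
\tfrac12|x-y|^2\ge\big(\tfrac12|y|^2-P^*(y)\big)+\big(\tfrac12|x|^2-P(x)\big),
\]
with equality for $x=\nb P^*(y)$. Both brackets are periodic, so the integral of the right side is the same for all couplings.
\end{proof}

We will also use an elementary fact. If $f\in C^{1,1}(\R)$ has period $l$ and $f''\ge-K$, then
\begin{equation}\label{semi}
|f'|\le Kl/2,\qquad |f'|^2\le 2K\osc f .
\end{equation}
Both bounds follow from $f(s+t)\ge f(s)+f'(s)t-Kt^2/2$, with $t=\pm l$ and $t=f'(s)/K$ respectively.

\subsection{Flow map}

\begin{proposition}\label{prop:flow}
For a regular solution, $U$ is continuous, bounded and Lipschitz in $y$. Its flow $\phi(t,\cdot)$ preserves each plane $\{y_3=z\}$ and the area on it, and
\[
\rho(t,\phi(t,y))=\rho_0(y),\qquad S(t)=\phi(t,S(0)),\qquad E[\rho(t)]=E[\rho_0].
\]
Regular solutions are determined by their initial data, and every classical solution is regular.
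\end{proposition}

\begin{proof}
\begin{enumerate}
\item For measurable $K\subset\Omega$ we have $|K|\le\nrm{\rho}_{L^\infty}|\nb P(K)|\le\nrm{\rho}_{L^\infty}\int_K\det D^2P$. So $\det D^2P$ is bounded below, and the potentials $P(t)$ are regular with a common $\nu$. Then $\nb P^*$ is uniformly Lipschitz in $y$. It is continuous in $t$ because $p$ is. The field $U=(\rd_2P^*-y_2,\,y_1-\rd_1P^*,\,0)$ is divergence free on each plane. The formulas for $\rho$ and $S$ follow from uniqueness for the continuity equation with a Lipschitz field.

\item Let $\phi_{t,s}$ be the flow from time $t$ to time $s$. Couple $\phi_{t,s}(y)$ with $\nb P^*(t,y)$. Since $U$ is orthogonal to $y-\nb P^*$,
\[
E[\rho(s)]\le\frac12\int|\phi_{t,s}(y)-\nb P^*(t,y)|^2\rho(t,y)\,dy=E[\rho(t)]+o(|s-t|),
\]
uniformly in $s,t$. Exchanging $s$ and $t$ shows that the energy is constant.

\item For uniqueness we argue as in \cite{FT}. Let $P$ and $P'$ be regular solutions with the same datum. Set $Y=\phi(t,\nb P_0)$ and $X=\nb P^*(t,Y)$, and define $Y',X'$ likewise. Both $X$ and $X'$ preserve the measure on $\Omega$. Adding the uniform convexity inequalities for $P$ at $X$ and for $P'$ at $X'$ gives
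\[
\nu|X'-X|^2\le(p-p')(X')-(p-p')(X)+(Y'-Y)\cdot(X'-X).
\]
The first two terms cancel after integration, so $\nu\nrm{X'-X}_{L^2}\le\nrm{Y'-Y}_{L^2}$. As $\rd_tY=J(Y-X)$, Gronwall's inequality gives $Y=Y'$ and $X=X'$. Hence $\nb P=\nb P'$.

\item For a classical solution and a test function $\chi$ on $\T\times\R$,
\[
\frac{d}{dt}\int_\Omega\chi(\nb P)\,dx=\int_\Omega\nb\chi(\nb P)\cdot J(\nb P-x)\,dx .
\]
So the solution is regular as long as $D^2P>0$. During this time, step 1 gives $\det D^2P\ge\nrm{\rho_0}_{L^\infty}^{-1}$. By continuity no eigenvalue of $D^2P$ can reach zero. \qedhere
\end{enumerate}
\end{proof}

\subsection{Local existence}

We include a proof of local existence in the layer, in the style of Ebin and Marsden \cite{EM}.

\begin{proposition}\label{prop:local}
If $p_0\in C^\infty(\Ob)$ and $Q=D^2P_0>0$ on $\Ob$, then \eqref{SG} has a classical solution on a short time interval.
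\end{proposition}

\begin{proof}
Fix $k\ge2$ and $\gamma\in(0,1)$. Let $\Pi$ be the horizontal projection in $\R^3$. Let $\mathbb P$ be the Leray projection onto divergence free fields tangent to $\rd\Omega$, whose kernel consists of gradients of periodic functions. For periodic fields $Z,\xi\in C^{k,\gamma}(\Ob)$ with $\xi_3=0$ on $\rd\Omega$, put
\[
X=\mathrm{id}+\xi,\qquad V=Z-\Pi\xi,\qquad \mathcal F(Z,\xi)=\big(\det DX-1,\ \mathbb P(DX^TV)\big).
\]
The curl of $DX^TV$ equals $\sum_i\nb V_i\times\nb X_i$, which lies in $C^{k-1,\gamma}$. By Schauder theory for the div--curl system, $\mathbb P(DX^TV)$ lies in $C^{k,\gamma}$, with a bilinear bound. Thus, for small $\xi$, $\mathcal F$ is a smooth map with values in pairs $(g,w)$, where $g\in C^{k-1,\gamma}$ has mean zero and $w=\mathbb Pw\in C^{k,\gamma}$.

We have $\mathcal F(\nb p_0,0)=0$. Since $D\xi^T\nb p_0=\nb(\xi\cdot\nb p_0)-D^2p_0\,\xi$, the derivative in $\xi$ at this point is
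\[
\xi\mapsto\big(\nb\cdot\xi,\ -\mathbb P(Q\xi)\big).
\]
This is an isomorphism. Indeed, the preimage of $(g,w)$ must be $\xi=Q^{-1}(\nb q-w)$, where $q$ solves
\[
\nb\cdot\big(Q^{-1}(\nb q-w)\big)=g\ \text{ in }\Omega,\qquad \big(Q^{-1}(\nb q-w)\big)_3=0\ \text{ on }\rd\Omega .
\]
This Neumann problem has a solution $q\in C^{k+1,\gamma}$, unique up to a constant. The implicit function theorem gives a smooth map $\Xi$ with $\mathcal F(Z,\Xi(Z))=0$ for $Z$ near $\nb p_0$.

Now solve $\rd_tZ=J(Z-\Xi(Z))$ with $Z(0)=\nb p_0$ by Picard iteration, and set $\xi=\Xi(Z)$. For small $t$, $X$ is a volume preserving diffeomorphism of $\Ob$. As $DX^TV$ is a gradient, $V=\nb p\circ X$ for a periodic $p$. Then $\nb P\circ X=\Pi x+Z$, whose time derivative is $J(Z-\xi)=J(\nb P\circ X-X)$. This is \eqref{SG} with $u=\rd_tX\circ X^{-1}$.
\end{proof}

\section{Stability and shift of the perturbed jet}

\subsection{Estimates near the jet}

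We first show that the jet maximizes the energy in a quantitative way.

\begin{lemma}\label{lem:coercive}
Let $\tilde\rho:\Omega\to[1-\kappa,1+\kappa]$ satisfy $\int_\Omega\tilde\rho=|\Omega|$ and $\nrm{\tilde\rho-1}_{L^2(\Omega)}=\nrm{\bar\rho-1}_{L^2(\Omega)}$. Choose $\tau$ so that $\int_\Omega\tilde\rho\,e^{i(y_2-\tau)}dy$ is real and non-negative. Then
\[
E[\bar\rho]-E[\tilde\rho]\ge c\,\nrm{\tilde\rho-\bar\rho_\tau}_{L^2(\Omega)}^2 .
\]
\end{lemma}

\begin{proof}
Put $f=\kappa\cos(y_2-\tau)$ and $\sigma=\tilde\rho-\bar\rho_\tau$. Norms and inner products are those of $L^2(\Omega)$.
\begin{enumerate}
\item We have $\nrm{f+\sigma}=\nrm f$ and, by the choice of $\tau$, $\langle f,f+\sigma\rangle\ge0$. Hence
\begin{equation}\label{fs}
\langle f,\sigma\rangle=-\tfrac12\nrm\sigma^2,\qquad \nrm\sigma^2\le2\nrm f^2 .
\end{equation}
The first positive Neumann eigenvalue of $-\Delta$ on $\Omega$ is $1$, with eigenfunctions $\cos y_2$ and $\sin y_2$. The next one is $\lambda$. The function $\sigma$ is orthogonal to $1$ and to $\sin(y_2-\tau)$. So its projection $\sigma_1$ onto the first eigenspace is a multiple of $f$, and by \eqref{fs},
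\[
\nrm{\sigma_1}^2=\frac{\nrm\sigma^4}{4\nrm f^2}\le\frac12\nrm\sigma^2 .
\]
The Neumann solution of $-\Delta w=\sigma$ therefore satisfies $\nrm{\nb w}^2\le\frac{\lambda+1}{2\lambda}\nrm\sigma^2$.

\item We use the Benamou--Brenier inequality \cite{BB00}: if $\rd_s\rho_s+\nb\cdot j=0$ for $0\le s\le1$, with no flux through $\rd\Omega$, then $W^2(\rho_0,\rho_1)\le\int_0^1\!\int|j|^2/\rho_s$. As in \cite{Pe}, we apply it to the linear interpolation $\rho_s=\bar\rho_\tau+s\sigma\ge1-\kappa$, with $j=\nb w$. This gives
\begin{equation}\label{W}
W^2(\tilde\rho,\bar\rho_\tau)\le\frac1{1-\kappa}\cdot\frac{\lambda+1}{2\lambda}\nrm\sigma^2 .
\end{equation}

\item Take an optimal coupling $(y,y')$ of $\tilde\rho$ and $\bar\rho_\tau$, and represent each pair in $\R^3$ so that $|y-y'|$ is its distance. Recall that $\nb\bar P^*_\tau(y')=y'-\nb f(y')$. Then $(y,\nb\bar P^*_\tau(y'))$ is a coupling of $\tilde\rho$ and $\mathbf 1_\Omega$. Since $|D^2f|\le\kappa$,
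\[
\tfrac12|y-y'+\nb f(y')|^2\le\tfrac12|\nb f(y')|^2+f(y)-f(y')+\tfrac{1+\kappa}2|y-y'|^2 .
\]
We integrate and use Lemma \ref{lem:dual}(d), \eqref{fs} and \eqref{W}:
\[
E[\tilde\rho]\le E[\bar\rho]-\frac12\Big(1-\frac{1+\kappa}{1-\kappa}\cdot\frac{\lambda+1}{2\lambda}\Big)\nrm\sigma^2 .
\]
The bracket is positive by \eqref{param}. \qedhere
\end{enumerate}
\end{proof}

For a regular potential $P$ and a shift $\tau$, we write
\[
\cD=\nrm{\rho-\bar\rho_\tau}_{L^2(\Omega)}^2+\int_{(\T\times\R)\setminus\Omega}\rho\,dy .
\]
The next lemma shows that $\cD$ controls both the velocity and the concentration of the Hessian. Its constants do not depend on the regularity constant $\nu$ of $P$.

\begin{lemma}\label{lem:elliptic}
Let $P$ be a regular potential with $\rho\le2$. Then
\begin{align}
\int_K\Delta P^*\,dy&\le C(|K|+\cD)\qquad\text{for every measurable }K\subset\Omega,\label{hess}\\
\nrm{U-\bar U_\tau}_{L^\infty(\Omega)}&\le C\cD^{1/16}.\label{vel}
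\end{align}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item On $\Ob$, set
\[
g=P^*-\bar P^*_\tau,\qquad A=D^2\bar P^*_\tau=\diag(1,\bar\rho_\tau,1),\qquad M=A^{-1/2}D^2P^*A^{-1/2}.
\]
Then $M\ge0$ and $q:=\det M=\rho/\bar\rho_\tau\le3$. By the arithmetic--geometric mean inequality, $\tr M\ge3q^{1/3}$. Let $\mathcal A=\diag(\bar\rho_\tau,1,\bar\rho_\tau)$. Since $\bar\rho_\tau$ depends only on $y_2$,
\[
\nb\cdot(\mathcal A\nb g)=\bar\rho_\tau(\tr M-3).
\]
The function $g$ is periodic in $y_h$. Its outward normal derivative is non-positive on both lids, because $\rd_3g=\rd_3P^*-y_3$ and $0\le\rd_3P^*\le1$. Hence, for every Lipschitz $\zeta\ge0$,
\begin{equation}\label{sub}
\int_\Omega\zeta\,\bar\rho_\tau(\tr M-3)\,dy\le-\int_\Omega\mathcal A\nb g\cdot\nb\zeta\,dy .
\end{equation}

\item Take $\zeta=1$. For $q\ge0$ we have $3(1-q^{1/3})\le(1-q)+2(1-q)^2$. Indeed, with $q=s^3$ the right side minus the left is $(1-s)^2\big(2(1+s+s^2)^2-s-2\big)\ge0$. Therefore
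\[
\int_\Omega\bar\rho_\tau(\tr M-3q^{1/3})\le3\int_\Omega\bar\rho_\tau(1-q^{1/3})\le\int_\Omega(\bar\rho_\tau-\rho)+2\int_\Omega\frac{(\rho-\bar\rho_\tau)^2}{\bar\rho_\tau}\le C\cD .
\]
In the last step we used that $\rho$ and $\bar\rho_\tau$ have the same total mass. The integrand on the left is non-negative, and
\[
\Delta P^*\le(1+\kappa)\tr M\le C(\tr M-3q^{1/3})+C.
\]
This proves \eqref{hess}.

\item Let $\omega=\osc_{\Ob}g$ and take $\zeta=g-\min g$ in \eqref{sub}. Since
\[
\bar\rho_\tau(\tr M-3)\ge3\bar\rho_\tau(q^{1/3}-1)\ge-3|\rho-\bar\rho_\tau|,
\]
we get $\nrm{\nb g}_{L^2(\Omega)}^2\le C\omega\cD^{1/2}$.

Convexity of $P^*$ gives $\rd_{11}g,\rd_{22}g\ge-2$, and $|\rd_3g|\le1$. By the first bound in \eqref{semi}, $|\nb g|\le C$. So $g$ differs from its mean by at least $\omega/4$ on a subset of $\Omega$ of volume at least $c\omega^3$. Poincar\'e's inequality now gives $\omega^5\le C\omega\cD^{1/2}$, that is, $\omega\le C\cD^{1/8}$.

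The second bound in \eqref{semi} yields $|\nb_hg|\le C\cD^{1/16}$. As $U-\bar U_\tau=-J\nb g$, this is \eqref{vel}. \qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}
(I) Let $\tilde\rho(t)=\bar\rho\circ\phi(t,\cdot)^{-1}$ be the density of the jet, transported by the perturbed flow. By Proposition \ref{prop:flow}, it satisfies the assumptions of Lemma \ref{lem:coercive}, and $\nrm{\rho(t)-\tilde\rho(t)}_{L^1}\le m$.

For densities of mass $|\Omega|$ supported in $\T\times[-1,2]$, the energy is Lipschitz with respect to the $L^1$ norm. To see this, keep an optimal coupling on the common part of two such densities and couple the remainder arbitrarily; the cost function is bounded. Conservation of energy then gives
\[
E[\tilde\rho(t)]\ge E[\rho(t)]-Cm=E[\rho_0]-Cm\ge E[\bar\rho]-Cm .
\]
Let $\tau(t)$ be an argument of the complex number
\[
b(t)=\int_\Omega\tilde\rho(t,y)e^{iy_2}\,dy=\int_\Omega\bar\rho(y)e^{i\phi_2(t,y)}\,dy .
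\]
Lemma \ref{lem:coercive} gives $\nrm{\tilde\rho(t)-\bar\rho_{\tau(t)}}_{L^2}^2\le Cm$. Since $|\rho-\tilde\rho|\le2$, we also have $\nrm{\rho-\tilde\rho}_{L^2}^2\le2m$. The mass of $\rho$ outside $\Omega$ is at most $m$, because $\tilde\rho$ vanishes there. This proves (I).

\medskip
(II) The bound on $U$ follows from (I) and \eqref{vel}. By (the proof of) (I), $|b(t)|\ge\frac12\kappa|\Omega|-Cm^{1/2}\ge c$ if $m_0$ is small. Also $b$ is $C^1$ and $b(0)>0$. So we may choose $\tau\in C^1$ with $\tau(0)=0$. The second component of $\bar U_\tau$ vanishes, and hence
\[
|\tau'|\le|b'|/|b|\le C\nrm{U_2}_{L^\infty(\Omega)}\le Cm^{1/16}. \qedhere
\]
\end{proof}

\section{Dynamics of the perturbed jet}

\subsection{Warm filaments}

For a compact set $\Gamma\subset\T$ and $d>0$, let
\[
N_d(\Gamma)=\{y_h+se_2:\ y_h\in\Gamma,\ |s|\le d\}\subset\T .
\]
The following lemma is the obstruction to regularity. It concerns a single potential.

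\begin{lemma}\label{lem:short}
There are $\eta\in(0,1)$ and $C>0$ with the following property. Let $P$ be a regular potential with $\rho\le2$, let $0<a<1$, and suppose that $\rd_3P^*(y_h,a)=0$ for all $y_h$ in a compact set $\Gamma\subset\T$. Then, for every shift $\tau$,
\[
a\,|N_{\eta a}(\Gamma)|\le C\cD .
\]
\end{lemma}

\begin{proof}
Write $d=\eta a$, $N=N_d(\Gamma)$ and $I=\int_{N\times(0,a)}\Delta P^*\,dy$. By \eqref{hess}, $I\le C(a|N|+\cD)$.
\begin{enumerate}
\item Let $y^0\in\Gamma$. The function $\rd_3P^*(y^0,\cdot)$ is non-negative and non-decreasing, so it vanishes on $[0,a]$. Thus the tangent plane $\Lambda$ of $P^*$ at $(y^0,a)$ does not depend on $y_3$, and it touches $P^*$ along the whole segment $\{y^0\}\times[0,a]$. As $P^*\ge\Lambda$, it is the tangent plane at every point of this segment.

\item Let $y_h=y^0+se_2$ with $|s|\le d$, and let $z\in(a/2,a)$. Convexity in $y_3$ gives
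\[
\frac a4\,\rd_3P^*(y_h,a/4)\le P^*(y_h,z)-P^*(y_h,a/4)\le P^*(y_h,z)-\Lambda(y_h).
\]
We bound the right side by Taylor's formula at $(y^0,z)$. The segment from $y^0$ to $y_h$ lies in $N$, so for almost every $(y_h,z)\in N\times(a/2,a)$,
\[
\frac a4\,\rd_3P^*(y_h,a/4)\le d\int_{-d}^d(\mathbf 1_N\,\rd_{22}P^*)(y_h+s'e_2,z)\,ds' .
\]
Integration over $N\times(a/2,a)$ yields $\frac{a^2}8\int_N\rd_3P^*(y_h,a/4)\,dy_h\le2d^2I$. With $K=N\times(0,a/4)$, we conclude that
\[
\int_K\rd_{33}P^*\,dy\le\int_N\rd_3P^*(y_h,a/4)\,dy_h\le16\eta^2I .
\]

\item By Hadamard's inequality, $\rho=\det D^2P^*\le\rd_{11}P^*\,\rd_{22}P^*\,\rd_{33}P^*$. H\"older's inequality gives
\[
\int_K\rho^{1/3}\,dy\le(16\eta^2)^{1/3}I\le C\eta^{2/3}(a|N|+\cD).
\]
On the other hand, $\rho^{1/3}\ge\frac12$ wherever $|\rho-\bar\rho_\tau|\le\frac12$. This holds in $\Omega$ outside a set of volume at most $4\cD$. Hence
\[
\tfrac18a|N|-2\cD\le C\eta^{2/3}(a|N|+\cD).
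\]
It remains to fix $\eta$ so that $C\eta^{2/3}\le\frac1{16}$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Breakdown in the layer}

We now follow a warm line under the flow. This gives a criterion for breakdown.

\begin{proposition}\label{prop:crit}
There are $c_1,C_1>0$ such that the following holds. Let $P_0$ be a regular potential satisfying \eqref{hyp}. Suppose that for some $a>0$,
\begin{equation}\label{warm}
\rd_3p_0(0,x_2,0)>a,\qquad |\rd_1p_0(0,x_2,0)|\le L/8\qquad\text{for all }x_2 .
\end{equation}
If
\begin{equation}\label{T}
T\ge C_1\Big(1+\frac m{a^2}\Big),\qquad (a+m^{1/16})\,T^2\le c_1,
\end{equation}
then there is no regular solution on $[0,T]$ with datum $P_0$.
\end{proposition}

\begin{proof}
Suppose that such a solution exists. We take $C_1\ge\max\{1,3L/\kappa\}$. We take $c_1$ so small that $a<1$, $m\le m_0$, and the bound $\varepsilon=Cm^{1/16}$ in Theorem \ref{thm:B}(II) satisfies
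\begin{equation}\label{small}
\varepsilon T^2\le\frac L{16},\qquad 2\eta a\le\frac L{4\kappa T}.
\end{equation}
\begin{enumerate}
\item \emph{The warm curve.} The map $x_2\mapsto\rd_2P_0(0,x_2,0)$ is an increasing homeomorphism of $\R$. So the curve $x_2\mapsto\nb_hP_0(0,x_2,0)$ is a graph $y_1=\gamma(y_2)$, and $|\gamma|\le L/8$ by \eqref{warm}. By Lemma \ref{lem:dual}(c), each point $y=(\gamma(s),s,a)$ lies outside $S(0)$ and satisfies $\rd_3P_0^*(y)=0$.

By Proposition \ref{prop:flow}, $\phi(t,y)$ stays outside $S(t)$. So $\rd_3P^*(t,\phi(t,y))$ takes values in $\{0,1\}$. It is continuous in $t$, and therefore it vanishes identically. Define
\[
(Y_1(s),Y_2(s),a)=\phi\big(T,(\gamma(s),s,a)\big)\in\R^3,\qquad 0\le s\le\pi/2,
\]
and let $\Gamma$ be the image of $(Y_1,Y_2)$ in $\T$. Lemma \ref{lem:short} at time $T$ and Theorem \ref{thm:B}(I) give
\begin{equation}\label{upper}
a\,|N_{\eta a}(\Gamma)|\le Cm .
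\end{equation}

\item \emph{Trajectories.} For $y\in\Omega$, Theorem \ref{thm:B}(II) gives $|\tau(t)|\le\varepsilon t$ and $|\phi_2(t,y)-y_2|\le\varepsilon t$. By \eqref{jet},
\[
|\rd_t\phi_1(t,y)-\kappa\sin y_2|\le\varepsilon+\kappa\big(|\phi_2(t,y)-y_2|+|\tau(t)|\big)\le\varepsilon(1+t).
\]
Integrating and using \eqref{small}, we find
\begin{equation}\label{traj}
|Y_1(s)-\kappa T\sin s|\le\frac L8+2\varepsilon T^2\le\frac L4,\qquad |Y_2(s)-s|\le\varepsilon T .
\end{equation}

\item \emph{Length of the filament.} Fix $\xi\in[0,L)$. At least $\kappa T/L-3/2\ge\kappa T/(2L)$ integers $j$ satisfy
\[
L/4\le\xi+jL\le\kappa T-L/4 .
\]
For each of them, \eqref{traj} and the intermediate value theorem give $s_j\in[0,\pi/2]$ with $Y_1(s_j)=\xi+jL$. If $j\ne k$, then
\[
\kappa T|s_j-s_k|\ge\kappa T|\sin s_j-\sin s_k|\ge L/2 .
\]
By \eqref{traj} and \eqref{small},
\[
|Y_2(s_j)-Y_2(s_k)|\ge\frac L{2\kappa T}-2\varepsilon T\ge\frac L{4\kappa T}\ge2\eta a .
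\]
The intervals of radius $\eta a$ around the points $Y_2(s_j)$ lie in $[-1,3]$, so they do not overlap modulo $2\pi$. Thus the section of $N_{\eta a}(\Gamma)$ at $y_1=\xi$ has length at least $\eta a\kappa T/L$. Integrating in $\xi$, we get
\[
|N_{\eta a}(\Gamma)|\ge\eta a\kappa T .
\]
\end{enumerate}
Comparison with \eqref{upper} gives $T\le Cm/a^2$, where $C$ does not depend on $C_1$. This contradicts \eqref{T} if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $G\in C_c^\infty(\R^2)$, supported in the open unit disc, with $G(\xi_1,\xi_3)=\xi_3$ near the origin. For small $\ell>0$, set $\mu=\ell^{1/16}$ and
\[
p_0(x)=\bar p(x)+\mu\ell^2G(x_1/\ell,x_3/\ell),\qquad |x_1|\le L/2,
\]
extended periodically. Then $\nrm{p_0-\bar p}_{C^{2,\alpha}}\le C_\alpha\ell^{1/16-\alpha}$. For small $\ell$ this is less than $\delta$, and $D^2P_0>0$. Proposition \ref{prop:local} gives a classical solution for a short time.

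The gradient $\nb P_0$ acts on $x_2$ by $F'$, and on $(x_1,x_3)$ by
\[
\Psi=\mathrm{id}+\mu\ell\,(\nb G)(\cdot/\ell).
\]
The map $\Psi$ is a diffeomorphism of $(\R/L\Z)\times\R$. It equals the identity outside the disc of radius $\ell$, moves points by at most $C\mu\ell$, and has Jacobian $1+O(\mu)$. Hence
\[
\rho_0(y)=(1+\kappa\cos y_2)\,\varrho(y_1,y_3),
\]
where $\varrho$ is the push-forward under $\Psi$ of the indicator of the strip $\{0<x_3<1\}$. The difference between $\varrho$ and this indicator vanishes outside the disc. Inside the disc it is $O(\mu)$, except in the layer $|y_3|\le C\mu\ell$, where it is bounded. So \eqref{hyp} holds, with room to spare, for $m=C\mu\ell^2$.

On the line $x_1=x_3=0$ we have $\rd_3p_0=\mu\ell$ and $\rd_1p_0=0$. So \eqref{warm} holds with $a=\mu\ell/2$. Let $T=C_1(1+m/a^2)$, so that $T\le C/\mu$. Then
\[
(a+m^{1/16})\,T^2\le C\big(\ell^{15/16}+\ell^{1/256}\big),
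\]
which is less than $c_1$ for small $\ell$. By Proposition \ref{prop:crit}, there is no regular solution on $[0,T]$. This is the assertion about weak solutions, and by Proposition \ref{prop:flow} it also excludes classical ones.

Finally, $\rho_0\in L^1$ depends continuously on $p_0\in C^2(\Ob)$. So \eqref{hyp} and \eqref{warm} persist in a $C^2$ neighborhood of $p_0$, with the same $a$ and $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rest}]
Choose an integer $n$ with $L/n<2\pi$. As $\kappa\to0$, $\bar p$ converges smoothly to $\frac12x_3^2$. So Theorem \ref{thm:A}, applied with period $L/n$ and small $\kappa$ and $\delta$, provides a datum in the given neighborhood. By uniqueness, a regular solution of period $L$ with this datum has period $L/n$. Hence none exists on $[0,T]$.
\end{proof}

\subsection{Fronts in the disc}

The reference flow is now the state of rest $\bar P=\frac12|x|^2$ in $B$. For this state, $\nb\bar P^*=\pr$ is the nearest point projection onto $\overline B$. The dual velocity $\bar U=J(y-\pr y)$ is Lipschitz. Its flow $\bar\phi(t,\cdot)$ rotates the circle of radius $r$ by the angle $t(1-1/r)_+$.

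For weak solutions we replace the flow map by the superposition principle \cite[Theorem 8.2.1]{AGS}. It states that if $\rho$ is a weakly continuous solution of the continuity equation with $\int_0^T\!\int|U|^2\rho<\infty$, then there is a measure on integral curves $Y(\cdot)$ of $U$ under which $Y(t)$ has distribution $\rho(t)$ for every $t$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
\begin{enumerate}
\item \emph{The data.} Let $\beta\ge0$ be a smooth function of the polar angle $\vartheta$, supported in $|\vartheta|\le1$, with $|\beta'|\le\frac12$ and $0<\beta(0)=\max\beta<\delta/2$. Let $\chi$ be smooth and convex on $(-\infty,0]$, with $\chi=0$ on $(-\infty,-1]$ and $\chi'(0)=1$. For small $\epsilon>0$, set
\[
P_{0,\epsilon}=\tfrac12r^2+\epsilon\,\beta(\vartheta)\,\chi\big((r-1)/\epsilon\big).
\]
In the polar frame, the Hessian has radial entry at least $1$, angular entry at least $1-O(\epsilon)$, and off-diagonal entry of size at most $\frac12+O(\epsilon)$. So it is positive definite. Moreover
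\[
\nb P_{0,\epsilon}=(r+\beta\chi')\,e_r+O(\epsilon),
\]
and $\nb P_{0,\epsilon}=x$ for $r\le1-\epsilon$. Hence $\nrm{\nb P_{0,\epsilon}-x}_{L^\infty}<\delta$. As $\epsilon\to0$, the energy tends to zero, and $\supp\rho_{0,\epsilon}$ converges in the Hausdorff distance to $\Sigma_0=\{r\le1+\beta(\vartheta)\}$.

Let $r_2=1+\beta(0)$. Define $T$ and $r_1\in(1,r_2)$ by $T(1-1/r_2)=2\pi$ and $T(1-1/r_1)=\pi$. The set $\Sigma_T=\bar\phi(T,\Sigma_0)$ satisfies
\begin{equation}\label{gap}
e_1\in\Sigma_T,\qquad r_1e_1\notin\Sigma_T,\qquad r_2e_1\in\Sigma_T .
\end{equation}
If the theorem fails, then along a sequence $\epsilon\to0$ there are weak solutions $P_\epsilon$ with $P_\epsilon(T)$ differentiable in $B$. By convexity, $P_\epsilon(T)\in C^1(B)$.

\item \emph{Stability and trajectories.} Along the curves of the superposition principle, $|\dot Y-JY|\le1$. So the supports of $\rho_\epsilon(t)$ are uniformly bounded, and the curves are uniformly Lipschitz. In particular the energy $\frac12W^2(\rho_\epsilon(t),\mathbf 1_B)$ is Lipschitz in $t$. For almost every $t$, almost every curve has a derivative at $t$ orthogonal to $Y(t)-\nb P_\epsilon^*(t,Y(t))$. The coupling used in step 2 of Proposition \ref{prop:flow} then shows that the energy has zero derivative almost everywhere. So it is conserved.

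Thus $\nrm{\nb P_\epsilon(t)-x}_{L^2(B)}\to0$ uniformly in $t$. The functions $P_\epsilon(t)$ are uniformly Lipschitz. After adding constants, $P_\epsilon(t)\to\bar P$ and $P_\epsilon^*(t)\to\bar P^*$ uniformly. Since $\bar P^*$ is $C^1$, the subdifferentials of $P_\epsilon^*(t)$ converge to $\pr$, locally uniformly in $y$ and uniformly in $t$. Gronwall's inequality gives $|Y(T)-\bar\phi(T,Y(0))|\to0$ uniformly over the curves. It follows that $\supp\rho_\epsilon(T)\to\Sigma_T$ in the Hausdorff distance.

\item \emph{The jump.} Since $\nb P_\epsilon(T)$ is continuous, its image is a dense subset of $\supp\rho_\epsilon(T)$. By \eqref{gap}, there are $x_\epsilon,x'_\epsilon\in B$ with
\[
\nb P_\epsilon(T,x_\epsilon)\to e_1,\qquad \nb P_\epsilon(T,x'_\epsilon)\to r_2e_1 .
\]
Every $x\in B$ belongs to the subdifferential of $P^*_\epsilon(T)$ at $\nb P_\epsilon(T,x)$. So both $x_\epsilon$ and $x'_\epsilon$ tend to $e_1$. By continuity, the segment joining them contains a point $x''_\epsilon$ with $|\nb P_\epsilon(T,x''_\epsilon)|=r_1$.

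Any limit point $y$ of $\nb P_\epsilon(T,x_\epsilon'')$ lies in $\Sigma_T$, and it satisfies $|y|=r_1$ and $\pr y=\lim x''_\epsilon=e_1$. Hence $y=r_1e_1$, which contradicts \eqref{gap}. \qedhere
\end{enumerate}
\end{proof}

\end{document}
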